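\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\cd}{\mathrm{cd}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\N{\mathbb N}
\def\G{\mathbb G}\def\LL{\mathbb L}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cU{\mathcal U}\def\cD{\mathcal D}
\def\km{\mathfrak m}

\begin{document}

\title[Ultraproducts of function fields]{Cohomological dimension of ultraproducts of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

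\begin{abstract}
We show that ultraproducts of function fields of complex threefolds have cohomological dimension $3$. Such ultraproducts occur as residue fields of valuations on the meromorphic function fields of Stein fourfolds, so this removes an algebraic obstruction to the latter having cohomological dimension~$4$. More generally, over $C_n$ fields of characteristic $0$, the vanishing modulo a prime of a symbol of length $4$ is a diophantine condition. The main tool is a bound for the symbol length in $K_2$ of a division algebra.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Meromorphic functions on Stein spaces}

Benoist proved in \cite{B1} that the field of germs of meromorphic functions along a connected Stein compact subset of a normal complex space of dimension $n$ has cohomological dimension $n$. This is the source of his quantitative results on the analytic Hilbert's 17th problem. One would like to dispense with compactness: if $S$ is a connected normal Stein space of dimension $n$, does $\cM(S)$ have cohomological dimension $n$? Benoist gave a positive answer for surfaces \cite{B2}, and he computed the \'etale cohomology of the ring $\cO(S)$ in all dimensions \cite{B3}.

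This question contains a purely algebraic one. A meromorphic function on $S$ may have infinitely many singular points, of unbounded complexity. A single identity in $\cM(S)$ therefore solves infinitely many algebraic problems at once, in a uniform way. Ultraproducts make this precise. We write $\cd_p$ for the cohomological dimension at a prime $p$.

\begin{prop}[Proposition \ref{propval}]
\label{propintro}
Let $S$ be a connected Stein manifold of dimension $n+1$. Let $\kappa$ be the ultrapower of $\C(x_1,\dots,x_n)$ along an ultrafilter on~$\N$. Then $\cd_p(\cM(S))\geq \cd_p(\kappa)+1$ for all primes $p$.
\end{prop}

\subsection{Ultraproducts and a question of Serre}

The function field of a complex variety of dimension $n$ has cohomological dimension $n$. The proof uses fibrations in curves and field extensions of uncontrolled degree, and it does not apply to the ultrapower $\kappa$. What $\kappa$ does inherit is the $C_n$ property: forms of degree $d$ in more than $d^n$ variables have nontrivial zeros.

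Serre asked whether $C_n$ fields have cohomological dimension $\leq n$ (see \cite[II, \S4.5]{CG}). This is true for $n\leq 2$ by the work of Merkurjev and Suslin \cite{MS1}, and at the prime $2$ as a consequence of the Milnor conjecture. Krashen and Matzri \cite{KM} settled the case where $p=3$ and $n\leq 4$. They also gave a general upper bound for $\cd_p$, which grows like $\log p$ as soon as $n\geq 3$. These results do not even show that an ultrapower of $\C(x,y,z)$ has finite cohomological dimension. We obtain the exact value.

\begin{thm}[Corollary \ref{corthreefolds}]
\label{th1}
An ultraproduct of function fields of complex algebraic threefolds has cohomological dimension $3$.
\end{thm}

The content of Theorem \ref{th1} is at the primes $p\geq 5$. Here is its consequence in Stein geometry.

\begin{cor}[Corollary \ref{corStein}]
\label{cor1}
Let $S$ be a connected normal Stein space of dimension $4$. Let $v$ be a valuation on $\cM(S)$ which is an ultraproduct of divisorial valuations centered at the points of a closed discrete subset of $S$. Then the henselization of $\cM(S)$ at $v$ has cohomological dimension $4$.
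\end{cor}

\subsection{Symbols of length $4$}

By the norm residue isomorphism theorem \cite{Voe}, Theorem \ref{th1} is a statement about symbols in Milnor $K$-theory. Over a field containing a primitive $p$-th root of unity, a symbol of length $2$ vanishes modulo $p$ if and only if a Severi--Brauer variety has a rational point. A symbol of length $3$ vanishes if and only if a reduced norm equation has a solution \cite{MS1}.

For longer symbols and odd $p$, Rost's norm varieties \cite{SJ} only detect the vanishing through closed points of degree prime to $p$. This degree is not bounded, so the criterion does not pass to ultraproducts. We refer to \cite{Krashen} for the links between splitting varieties and symbol length problems. Our main result is a criterion in terms of rational points, in length $4$, over $C_n$ fields.

\begin{thm}[Theorem \ref{thdioph}]
\label{th2}
Fix a prime $p$ and an integer $n\geq 0$. There is a morphism $Y\to\G_m^4$ of schemes of finite type over $\Q(\zeta_p)$ with the following property. If $F$ is a $C_n$ field containing $\Q(\zeta_p)$ and $a,b,c,d\in F^*$, then $\{a,b,c,d\}$ vanishes in $K_4^M(F)/p$ if and only if $(a,b,c,d)$ lifts to $Y(F)$.
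\end{thm}

The integer $n$ is arbitrary here. It follows that, among $C_n$ fields of characteristic~$0$, having cohomological dimension $\leq 3$ is a first-order property (Theorem~\ref{thcd}).

\subsection{Symbol length in $K_2$ of a division algebra}

Let $D$ be the symbol algebra $(a,b)$ of degree $p$. By \cite{MS2}, the symbol $\{a,b,c,d\}$ vanishes modulo $p$ exactly when $\{c,d\}$ is the reduced norm of an element of $K_2(D)$. By a theorem of Rehmann~\cite{Rehmann}, this element is a product of noncommutative symbols $c(x,y)$ with $x,y\in D^*$. Theorem~\ref{th2} follows from a bound on the number of factors.

\begin{thm}[Theorem \ref{thlength}]
\label{th3}
Let $D$ be a division algebra of dimension $\delta$ over a $C_n$ field, and let $m\geq 1$ be odd. Every class in $K_2(D)/m$ is represented by a product $c(x_1,y_1)\cdots c(x_g,y_g)$ with $2g<\delta m^n$.
\end{thm}

When $D$ is commutative, the existence of such a bound is due to Matzri \cite{Matzri}, in the language of Brauer groups. We borrow his basic idea: a long sum of symbols can be rewritten so that one slot is the value of a form in many variables, and a zero of this form shortens the sum.

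Matzri's argument does not apply directly to the subgroup of reduced norms in $K_2(F)$. To stay in this subgroup, one would take a reduced norm at each step, and the degree of the form would grow exponentially. We avoid this by never leaving~$D$. We represent a class by a $D^*$-local system on a surface, and we cut and reglue it along a chain of curves. The monodromy along the last curve is then a $D$-valued diagonal form in the gluing parameters, whose degree stays equal to $m$. The regluing operation is the familiar bending of surface group representations. The particular moves that we use are close to the noncommutative cluster transformations considered by Kontsevich.

\subsection{What is not proved}

Our results fall short of the question that motivated them. We do not prove that $\cM(S)$ has cohomological dimension $4$ when $S$ is a Stein fourfold: Corollary \ref{cor1} only verifies a necessary condition. We do not answer Serre's question for general $C_3$ fields. Nor do we know whether Theorem~\ref{th1} extends to varieties of dimension $\geq 4$, for which our method would require an analogue of Theorem~\ref{th3} for higher $K$-groups.

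\subsection{Structure of the article}

Theorem \ref{th3} is proved in Section \ref{secK2}. We combine it with the theory of the reduced norm in Section \ref{secsymbols} to obtain Theorem \ref{th2}. The applications to cohomological dimension and to Stein spaces appear in Section \ref{seccd}.

\section{The group $K_2$ of a division algebra}
\label{secK2}

In this section, $F$ is a field, $D$ is a division algebra of finite dimension $\delta$ over~$F$, and $m\geq 1$ is an odd integer. We set ${}^xy:=xyx^{-1}$ and $[x,y]:=xyx^{-1}y^{-1}$.

\subsection{Noncommutative symbols}
\label{parsymbols}

Let $\Lambda$ be a ring with Steinberg group $\St(\Lambda)$. Recall that $K_2(\Lambda)$ is the kernel of $\St(\Lambda)\to\GL(\Lambda)$, and is central in $\St(\Lambda)$. For $x\in\Lambda^*$, let $h(x)\in\St(\Lambda)$ be the standard lift $h_{12}(x)$ of $\mathrm{diag}(x,x^{-1},1,\dots)$. Define
$$c(x,y):=h(x)h(y)h(yx)^{-1}\quad\textrm{ for }x,y\in\Lambda^*.$$
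This element lifts $\mathrm{diag}([x,y],1,\dots)$. Therefore
\begin{equation}
\label{word}
c(x_1,y_1)\cdots c(x_g,y_g)\in K_2(\Lambda)\quad\textrm{ whenever }\quad[x_1,y_1]\cdots[x_g,y_g]=1.
\end{equation}
This construction is functorial in $\Lambda$. If $\Lambda$ is a field, then $c(x,y)$ is the Steinberg symbol $\{x,y\}$, up to a sign that depends only on conventions.

\begin{thm}[Rehmann \cite{Rehmann}]
\label{thRehmann}
The subgroup $U_D\subset\St(D)$ generated by the $c(x,y)$ contains $K_2(D)$. For all $x,y,z\in D^*$, one has
\begin{align}
c(xy,z)&=c({}^xy,{}^xz)\,c(x,z),\label{U1}\\
c(x,yz)\,c(y,zx)\,c(z,xy)&=1.\label{U2}
\end{align}
\end{thm}

If $x,y\in D^*$ commute, we let $x\wedge y\in H_2(D^*,\Z)$ be the image of the fundamental class of the torus by the associated morphism $\Z^2\to D^*$. More generally, a $D^*$-local system $\LL$ on a closed connected oriented surface $\Sigma$ is classified by a map $\Sigma\to BD^*$. It thus defines a class $[\Sigma,\LL]\in H_2(D^*,\Z)$. Here $D^*$ is viewed as a discrete group.

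\begin{lem}
\label{lemsigma}
There is a surjective morphism $\sigma:H_2(D^*,\Z)\to K_2(D)/m$ with the following property. If $\LL$ has monodromies $x_1,y_1,\dots,x_g,y_g$ along standard generators of $\pi_1(\Sigma)$, then $\sigma[\Sigma,\LL]$ is the class of $c(x_1,y_1)\cdots c(x_g,y_g)$. Moreover, every element of $H_2(D^*,\Z)$ is of the form $[\Sigma,\LL]$.
\end{lem}

\begin{proof}
Let $D^*\wedge D^*$ be the group with generators $\langle x,y\rangle$ for $x,y\in D^*$ and relations
$$\langle xy,z\rangle=\langle {}^xy,{}^xz\rangle\langle x,z\rangle,\qquad \langle z,xy\rangle=\langle z,x\rangle\langle {}^xz,{}^xy\rangle,\qquad\langle x,x\rangle=1.$$
By a theorem of Miller \cite{Miller} (see also \cite{BL}), the kernel of the commutator map $D^*\wedge D^*\to D^*$ is isomorphic to $H_2(D^*,\Z)$, in such a way that $\prod_j\langle x_j,y_j\rangle$ corresponds to $[\Sigma,\LL]$. As $\langle x,y\rangle^{-1}=\langle y,x\rangle$, this gives the last assertion.

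Taking $x=y=1$ in \eqref{U1} shows that $c(1,z)=1$. Taking $z=1$ in \eqref{U2} then shows that $c(y,x)=c(x,y)^{-1}$. Inverting \eqref{U1}, we deduce that the $c(x,y)$ satisfy the first two relations above. The element $c(x,x)\in K_2(D)$ has order dividing $2$, so it lies in $mK_2(D)$. We get a surjection $D^*\wedge D^*\to U_D/mK_2(D)$ compatible with the commutator maps to $D^*$. The induced map on their kernels is $\sigma$.
\end{proof}

\subsection{Regluing a local system}
\label{parreglue}

Let $\LL$ be a $D^*$-local system on $\Sigma$. Let $C\subset\Sigma$ be an oriented simple closed curve. Fix $P\in C$ and a trivialization of the fiber of~$\LL$ at $P$, and let $u\in D^*$ be the monodromy along $C$. An element $z\in D^*$ that commutes with $u$ defines an automorphism of the restriction of $\LL$ to a thin annulus $A$ running parallel to $C$.

Cutting along the core of $A$ and regluing by this automorphism yields a local system $\LL'$, which coincides with $\LL$ outside $A$. We say that $\LL'$ is obtained by \textit{twisting along $C$ by $z$}. For a path that crosses $A$ once, next to $P$, the parallel transport is modified by the insertion of a factor $z$ or $z^{-1}$. We are free to choose the direction of crossing for which the factor is $z$.

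\begin{lem}
\label{lemtwist}
Keep the above notation.
\begin{enumerate}[(i)]
\item One has $[\Sigma,\LL']-[\Sigma,\LL]=\pm\, u\wedge z$ in $H_2(D^*,\Z)$.
\item Assume that $z=t^m$ or that $z=t^m(s^m+u)$, with $t\in F^*$ and $s\in F$. Then $\sigma[\Sigma,\LL']=\sigma[\Sigma,\LL]$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose classifying maps for $\LL$ and $\LL'$ that agree outside the interior of $A$. Their restrictions to $A$ glue to a map from the double of $A$ to $BD^*$, which represents $[\Sigma,\LL']-[\Sigma,\LL]$. This double is a torus, with monodromies $u$ and $z^{\pm1}$. This proves~(i).

In (ii), both $u$ and $z$ belong to the subfield $L:=F(u)$ of $D$. By (i) and Lemma~\ref{lemsigma}, it suffices to check that $\{u,z\}\in mK_2(L)$. This is clear for $z=t^m$, so we may assume that $z=s^m+u$ by bimultiplicativity. If $s=0$, then $\{u,z\}=\{u,-1\}$, and $-1$ is an $m$-th power. If $s\neq 0$, write $u=(-s)^mv$, so that $z=s^m(1-v)$. Then $\{u,z\}\equiv\{v,1-v\}=0$ modulo $m$.
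\end{proof}

\subsection{Lowering the genus}

The next proposition is the key step of the article.

\begin{prop}
\label{propgenus}
Let $\LL$ be a $D^*$-local system on a closed connected oriented surface $\Sigma$ of genus $g\geq 1$. Assume that any $\delta$ diagonal forms of degree $m$ in $2g+1$ variables over $F$ have a nontrivial common zero. Then there exists a $D^*$-local system $\LL''$ on a closed connected oriented surface $\Sigma''$ of genus $g-1$ with $\sigma[\Sigma'',\LL'']=\sigma[\Sigma,\LL]$.
\end{prop}

\begin{proof}
We proceed in four steps.

\begin{Step}
We choose a chain of curves.
\end{Step}

There exist oriented simple closed curves $C_0,\dots,C_{2g}$ on $\Sigma$ such that $C_j$ and $C_{j+1}$ meet transversally in a single point $P_j$, and such that $C_i\cap C_j=\varnothing$ if $|i-j|\geq 2$. To see it, view $\Sigma$ as a double cover of the sphere branched at $2g+2$ aligned points, and take the inverse images of the segments joining consecutive branch points. Choose also a point $P_{2g}\in C_{2g}$ distinct from $P_{2g-1}$, and trivialize the fibers of $\LL$ at $P_0,\dots,P_{2g}$.

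For $0\leq j<2g$, the points $P_j$ and $P_{j+1}$ cut the oriented curve $C_{j+1}$ into an arc from $P_{j+1}$ to $P_j$ and an arc from $P_j$ to $P_{j+1}$. Let $b_j\in D^*$ and $a_j\in D^*$ be the respective parallel transports of $\LL$. The monodromy along $C_{j+1}$ based at $P_{j+1}$ is $a_jb_j$. Twists along $C_0,\dots,C_{j-1}$ do not affect $a_j$ and $b_j$, because these curves are disjoint from $C_{j+1}$. A subsequent twist along $C_j$ by $z$, with base point $P_j$ and a suitable direction of crossing, changes this monodromy into
\begin{equation}
\label{newmonodromy}
a_j\,z\,b_j.
\end{equation}

\begin{Step}
We solve a system of diagonal equations.
\end{Step}

For $(s_0,\dots,s_{2g})\in F^{2g+1}$, define $w_0,\dots,w_{2g}\in D$ by
\begin{equation}
\label{recursion}
w_0:=s_0^m\quad\textrm{ and }\quad w_{j+1}:=s_{j+1}^m+a_jw_jb_j.
\end{equation}
As $F$ is central in $D$, one has $w_{2g}=\sum_j e_js_j^m$ for some $e_j\in D$ that do not depend on the $s_j$. In an $F$-basis of $D$, the equation $w_{2g}=0$ is a system of $\delta$ diagonal forms of degree $m$. Fix a nontrivial solution.

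Let $i$ be the smallest index with $s_i\neq 0$, so that $w_i=s_i^m\neq 0$. Let $k>i$ be the smallest index with $w_k=0$. Then $w_i,\dots,w_{k-1}$ are invertible, and
\begin{equation}
\label{last}
a_{k-1}w_{k-1}b_{k-1}=-s_k^m=(-s_k)^m.
\end{equation}
In particular $s_k\neq 0$.

\begin{Step}
We make the monodromy along $C_k$ trivial.
\end{Step}

Set $z_j:=w_j$ for $i\leq j<k-1$, and $z_{k-1}:=(-s_k)^{-m}w_{k-1}$. We twist successively along $C_i,\dots,C_{k-1}$ by $z_i,\dots,z_{k-1}$. Let us check by induction that each of these twists is defined and falls under Lemma \ref{lemtwist} (ii).

The element $z_i$ is the $m$-th power of an element of $F^*$, which settles the first twist. Let $j$ be such that $i<j<k$. After the twist along $C_{j-1}$ by $z_{j-1}=w_{j-1}$, the monodromy along $C_j$ based at $P_j$ is $u_j:=a_{j-1}w_{j-1}b_{j-1}$, by \eqref{newmonodromy}. By \eqref{recursion}, one has $w_j=s_j^m+u_j$. Hence $z_j$ commutes with $u_j$ and has the required form.

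The resulting local system $\LL'$ thus satisfies $\sigma[\Sigma,\LL']=\sigma[\Sigma,\LL]$. By \eqref{newmonodromy} and \eqref{last}, its monodromy along $C_k$ is $a_{k-1}z_{k-1}b_{k-1}=1$.

\begin{Step}
We perform a surgery along $C_k$.
\end{Step}

The curve $C_k$ does not separate $\Sigma$, since it meets $C_{k-1}$ transversally in one point. Surgery along $C_k$ therefore produces a connected surface $\Sigma''$ of genus $g-1$. As the monodromy along $C_k$ is trivial, the local system $\LL'$ extends to the trace of this surgery, which is an oriented cobordism between $\Sigma$ and $\Sigma''$. Its restriction $\LL''$ to~$\Sigma''$ satisfies $[\Sigma'',\LL'']=[\Sigma,\LL']$.
\end{proof}

\begin{thm}
\label{thlength}
Assume that $F$ is a $C_n$ field. Every class in $K_2(D)/m$ is represented by an element of the form \eqref{word} with $2g<\delta m^n$.
\end{thm}

\begin{proof}
By Lemma \ref{lemsigma}, the class may be written $\sigma[\Sigma,\LL]$. Choose $\Sigma$ of minimal genus~$g$. We may assume that $g\geq 1$. By the theorem of Lang and Nagata \cite{Lang,Nagata}, any $\delta$ forms of degree $m$ in more than $\delta m^n$ variables over $F$ have a nontrivial common zero. Proposition \ref{propgenus} thus forces $2g+1\leq\delta m^n$.
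\end{proof}

\section{Uniform vanishing of symbols}
\label{secsymbols}

From now on, all fields have characteristic $0$, and $p$ is a prime number. We write $K$-groups additively.

\subsection{The reduced norm}

Let $F$ be a field containing a primitive $p$-th root of unity $\zeta$. For $a,b\in F^*$, we let $(a,b)$ denote the associated symbol algebra of degree~$p$. We rely on the following results.

\begin{thm}[Merkurjev, Suslin]
\label{thMS}
Set $D:=(a,b)$.
\begin{enumerate}[(i)]
\item A sum $\sum_j\{e_j,f_j\}$ lies in $pK_2(F)$ if and only if $\bigotimes_j(e_j,f_j)$ is a matrix algebra over $F$.
\item If $F$ is algebraically closed in a field $E$, then $K_2(F)\to K_2(E)$ is injective.
\item There is a morphism $\Nrd:K_2(D)\to K_2(F)$ which is compatible with extensions of $F$, and which is the Morita isomorphism when $D$ is split.
\item An element $\beta\in K_2(F)$ is in the image of $\Nrd$ if and only if $\{a,b\}\cdot\beta$ vanishes in $K_4^M(F)/p$.
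\end{enumerate}
\end{thm}

Assertions (i) and (iii) are proved in \cite{MS1}, and (ii) in \cite{Suslin}. By \cite{MS1}, the image of $\Nrd$ is generated by the norms from the finite splitting fields of $D$. Assertion (iv) then follows from the computation in \cite{MS2} of the kernel of multiplication by a symbol (see also \cite{KL}).

\subsection{Ultraproducts}

Let $(F_i)_{i\in I}$ be fields, each endowed with a primitive $p$-th root of unity. Let $F$ be their ultraproduct along an ultrafilter $\cU$ on $I$. A property holds \textit{for almost all $i$} if the set of those $i$ for which it holds belongs to $\cU$. When $x$ is an element of an ultraproduct, we let $(x_i)$ denote a representative.

We use \L o\'s's theorem freely. For instance, if $R\subset F$ is a finitely generated subring, there are ring morphisms $R\to F_i$, for almost all $i$, that induce the inclusion of $R$ in~$F$. For $a,b\in F^*$, the algebra $D:=(a,b)$ is the ultraproduct of the $D_i:=(a_i,b_i)$.

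\begin{lem}
\label{lemNrd}
Let $x_1,y_1,\dots,x_g,y_g\in D^*$ be such that $\prod_j[x_j,y_j]=1$. Set $\gamma:=\prod_jc(x_j,y_j)$, and write $\Nrd(\gamma)=\sum_{l=1}^r\{e_l,f_l\}$ in $K_2(F)$. Then, for almost all~$i$, the element $\gamma_i:=\prod_jc(x_{j,i},y_{j,i})$ lies in $K_2(D_i)$ and satisfies
\begin{equation}
\label{eqNrd}
\Nrd(\gamma_i)=\sum_{l=1}^r\{e_{l,i},f_{l,i}\}\quad\textrm{ in }K_2(F_i).
\end{equation}
\end{lem}

\begin{proof}
Let $E$ be the function field of the Severi--Brauer variety of $D$, and choose an isomorphism $D\otimes_FE\simeq M_p(E)$. By Theorem \ref{thMS} (iii), the image of $\gamma$ in $K_2(M_p(E))\simeq K_2(E)$ is $\sum_l\{e_l,f_l\}$.

Let $R\subset F$ be a finitely generated subring containing $1/p$ and $\zeta$, the elements $a$, $b$, $e_l$, $f_l$ and their inverses, and the coordinates of the $x_j^{\pm1}$ and $y_j^{\pm1}$ in the standard basis of $D$. Let $\cD$ be the Azumaya algebra $(a,b)$ over $R$. Formula \eqref{word} defines a lift of $\gamma$ to $K_2(\cD)$.

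The field $E$ is the filtered colimit of the rings $\cO(U)$, where $R$ runs over such subrings and $U$ over the nonempty affine open subsets of the Severi--Brauer scheme of~$\cD$. The functor $K_2$ commutes with filtered colimits. We may therefore choose $R$ and $U$ so that our splitting comes from an isomorphism $\cD\otimes_R\cO(U)\simeq M_p(\cO(U))$, and so that the image of $\gamma$ in $K_2(\cO(U))$ is $\sum_l\{e_l,f_l\}$. After inverting an element of~$R$, we may also assume that $U\to\Spec(R)$ is surjective.

For almost all $i$, we can base change by $R\to F_i$. The scheme $U_{F_i}$ is a nonempty open subset of the Severi--Brauer variety of $D_i$, whose function field we denote by~$E_i$. By Theorem \ref{thMS} (iii), the two sides of \eqref{eqNrd} have the same image in $K_2(E_i)$. They are equal by Theorem \ref{thMS} (ii).
\end{proof}

\begin{prop}
\label{propultra}
Assume that all the $F_i$ are $C_n$ fields, and fix $a,b,c,d\in F^*$. If $\{a_i,b_i,c_i,d_i\}$ vanishes in $K_4^M(F_i)/p$ for almost all $i$, then $\{a,b,c,d\}$ vanishes in $K_4^M(F)/p$.
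\end{prop}

\begin{proof}
If $p=2$, a symbol vanishes if and only if the associated Pfister form is isotropic \cite{EL}, and \L o\'s's theorem concludes. Assume that $p$ is odd.

If $D=(a,b)$ is split, then $\{a,b\}\in pK_2(F)$ and we are done. Otherwise $D$ is a division algebra, as its degree is prime. Hence so is $D_i$ for almost all $i$. Theorem \ref{thMS}~(iv) shows that $\{c_i,d_i\}$ is the reduced norm of an element of $K_2(D_i)$.

Set $g:=(p^{n+2}-1)/2$. We apply Theorem \ref{thlength} to this element, with $\delta=p^2$ and $m=p$, adding factors $c(1,1)$ if needed. For almost all $i$, we obtain an element $\gamma_i=\prod_{j=1}^gc(x_{j,i},y_{j,i})$ of $K_2(D_i)$ such that
\begin{equation}
\label{congr}
\Nrd(\gamma_i)-\{c_i,d_i\}\in pK_2(F_i).
\end{equation}
Because $g$ does not depend on $i$, these data define elements $x_1,y_1,\dots,x_g,y_g$ of $D^*$ with $\prod_j[x_j,y_j]=1$. Set $\gamma:=\prod_jc(x_j,y_j)$ and write $\Nrd(\gamma)=\sum_l\{e_l,f_l\}$.

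By Lemma \ref{lemNrd}, by \eqref{congr} and by Theorem \ref{thMS} (i), the algebra $(d_i,c_i)\otimes\bigotimes_l(e_{l,i},f_{l,i})$ is split for almost all $i$. These algebras have the same dimension, so their ultraproduct $(d,c)\otimes\bigotimes_l(e_l,f_l)$ is split. Theorem \ref{thMS} (i), now applied over $F$, shows that $\Nrd(\gamma)-\{c,d\}\in pK_2(F)$. Finally $\{a,b\}\cdot\Nrd(\gamma)$ vanishes modulo $p$ by Theorem~\ref{thMS}~(iv), and hence so does $\{a,b,c,d\}$.
\end{proof}

\subsection{A diophantine criterion}

Set $k_0:=\Q(\zeta_p)$. We say that a morphism $Y\to\G_m^4$ of affine $k_0$-schemes of finite type is \textit{splitting} if, for every field $F\supset k_0$ and every $(a,b,c,d)$ in the image of $Y(F)$, the symbol $\{a,b,c,d\}$ vanishes in $K_4^M(F)/p$.

\begin{lem}
\label{lemwitness}
If $F\supset k_0$ is a field and $\{a,b,c,d\}$ vanishes in $K_4^M(F)/p$, then $(a,b,c,d)$ lifts to $Y(F)$ for some splitting morphism $Y\to\G_m^4$.
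\end{lem}

\begin{proof}
By the definition of Milnor $K$-theory, the vanishing is a consequence of finitely many multilinearity and Steinberg relations. Take for $Y$ the spectrum of the $k_0$-subalgebra of $F$ generated by $a,b,c,d$, by the elements of $F^*$ that appear in these relations, and by the inverses of all of them. The same relations hold at every point of $Y$ with values in a field.
\end{proof}

\begin{thm}
\label{thdioph}
For every $n\geq 0$, there exists a splitting morphism $Y\to\G_m^4$ with the following property. If $F\supset k_0$ is a $C_n$ field and $\{a,b,c,d\}$ vanishes in $K_4^M(F)/p$, then $(a,b,c,d)$ lifts to $Y(F)$.
\end{thm}

\begin{proof}
As $k_0$ is countable, there are countably many splitting morphisms up to isomorphism. Enumerate them, and let $Y_i\to\G_m^4$ be the disjoint union of the first~$i$ of them. It is again splitting.

Assume that no $Y_i$ has the required property. For each $i\in\N$, we may then choose a $C_n$ field $F_i\supset k_0$ and a point $(a_i,b_i,c_i,d_i)\in(F_i^*)^4$ whose symbol vanishes, but which does not lift to $Y_i(F_i)$. Let $F$ be the ultraproduct of the $F_i$ along a nonprincipal ultrafilter. By Proposition \ref{propultra} and Lemma \ref{lemwitness}, the resulting point $(a,b,c,d)$ lifts to $Y_N(F)$ for some $N$. By \L o\'s's theorem, the point $(a_i,b_i,c_i,d_i)$ lifts to $Y_N(F_i)$ for some $i\geq N$. This is a contradiction, as $Y_N\subset Y_i$.
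\end{proof}

\section{Applications to cohomological dimension}
\label{seccd}

\subsection{Fields of cohomological dimension $3$}

\begin{thm}
\label{thcd}
Fix $n\geq 0$ and a prime $p$. The class of $C_n$ fields $F$ of characteristic~$0$ with $\cd_p(F)\leq 3$ is axiomatizable by first-order sentences in the language of rings. In particular, it is stable under ultraproducts.
\end{thm}

\begin{proof}
Being a $C_n$ field of characteristic $0$ is a first-order property. Let $F$ be such a field. Passing to a $p$-Sylow subgroup of its absolute Galois group (see \cite[I, \S3.3 and \S4.1]{CG}), one sees that $\cd_p(F)\leq 3$ if and only if $H^4(L,\Z/p)=0$ for all finite extensions $L$ of $F$ that contain a primitive $p$-th root of unity. By the norm residue isomorphism theorem \cite{Voe}, this means that all symbols of length $4$ over such fields $L$ vanish modulo $p$.

These fields $L$ are $C_n$ fields \cite{Lang,Nagata}. Taking $Y$ as in Theorem \ref{thdioph}, the condition is thus that $Y(L)\to(L^*)^4$ be onto for all such $L$ and all embeddings of $k_0$ in $L$. For each $e\geq 1$, one can write the extensions of degree $e$ as $F[t]/(P)$ and quantify over the coefficients of the monic irreducible polynomial $P$. This turns the condition on extensions of degree $e$ into a first-order sentence about $F$.
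\end{proof}

\begin{cor}
\label{corthreefolds}
Let $F$ be an ultraproduct of function fields $F_i$ of integral threefolds over algebraically closed fields of characteristic $0$. Then $\cd_p(F)=3$ for all primes~$p$.
\end{cor}

\begin{proof}
The $F_i$ are $C_3$ fields of cohomological dimension $3$ (see \cite{Lang} and \cite[II, \S4.2]{CG}). Theorem \ref{thcd} shows that $\cd_p(F)\leq 3$.

Let $a_i,b_i,c_i\in F_i$ be local coordinates at a smooth closed point. The symbol $\{a_i,b_i,c_i\}$ is nonzero modulo $p$, as one sees by taking iterated residues. If $\{a,b,c\}$ vanished in $K_3^M(F)/p$, the finitely many relations that witness this would hold in almost all $F_i$. Hence $H^3(F,\Z/p)\simeq K_3^M(F)/p$ is nonzero.
\end{proof}

\subsection{Valuations on fields of meromorphic functions}

Let $S$ be a connected normal Stein space of dimension $n+1$. Let $(s_i)_{i\in\N}$ be distinct points forming a closed discrete subset of $S$. For each $i$, let $v_i$ be a divisorial valuation of $\Frac(\cO_{S,s_i})$ centered at the maximal ideal $\km_i$. Its value group is $\Z$, and its residue field $\kappa_i$ is the function field of a complex algebraic variety of dimension $n$.

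Fix an ultrafilter $\cU$ on $\N$. The ultraproduct of the $v_i$ is a valuation on the ultraproduct of the fields $\Frac(\cO_{S,s_i})$. Let $v$ be its restriction to the subfield $\cM(S)$, and let $\cM(S)_v^h$ be the henselization. The use of ultrafilters on discrete sets to study rings of holomorphic functions is classical (see \cite{Henriksen}).

\begin{prop}
\label{propval}
The residue field of $v$ is the ultraproduct $\kappa$ of the $\kappa_i$. For all primes $p$, one has
$$\cd_p(\cM(S))\geq\cd_p(\cM(S)_v^h)=\cd_p(\kappa)+1.$$
\end{prop}

\begin{proof}
Let $f_i\in\cO_{S,s_i}$ be nonzero germs, and choose integers $N_i>v_i(f_i)$. By Cartan's Theorem B, there exists $f\in\cO(S)$ with $f\equiv f_i$ modulo $\km_i^{N_i}$ for all $i$. Then $v_i(f/f_i-1)>0$ for all $i$. Applying this to numerators and denominators shows that $v$ has the same value group and the same residue field as the ultraproduct of the~$v_i$. Its residue field is thus $\kappa$, and its value group $\Gamma$ is the ultrapower of $\Z$. In particular $\Gamma/m\Gamma\simeq\Z/m$ for all $m\geq 1$.

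As $\kappa$ contains $\C$, ramification theory shows that the absolute Galois group of $\cM(S)_v^h$ is the product of $\widehat{\Z}$ and of the absolute Galois group of $\kappa$. This gives the equality. The inequality holds because $\cM(S)_v^h$ is algebraic over $\cM(S)$.
\end{proof}

If $S$ is a manifold and $v_i$ is the order of vanishing at $s_i$, then $\kappa_i=\C(x_1,\dots,x_n)$, and we recover Proposition \ref{propintro}. Combining Proposition \ref{propval} with Corollary \ref{corthreefolds} yields our last statement.

\begin{cor}
\label{corStein}
If $S$ has dimension $4$, then $\cd_p(\cM(S)_v^h)=4$ for all primes $p$.
\end{cor}

\end{document}
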